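\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\qed{\hskip 1.3em\hfill\rule{6pt}{6pt}}
\newenvironment{proof}{\noindent{\it Proof.}}{\qed\vspace*{2ex}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cP{{\cal P}}
\def\cQ{{\cal Q}}
\def\cT{{\cal T}}
\def\Tr{{\rm Tr}}

\begin{document}

\title{\bf The Erd\H os--Lov\'asz problem for $3$-chromatic $k$-uniform cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $3$-chromatic $k$-uniform clique is a family of pairwise intersecting $k$-sets such that every
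$2$-coloring of the vertices leaves some member monochromatic. Let $M(k)$ be the largest size of
such a family. In 1975 Erd\H os and Lov\'asz proved
$\lfloor (e-1)k!\rfloor\leq M(k)\leq k^k$, two bounds whose ratio is roughly $e^k$.
We close this exponential gap. By prescribing the kernels of the family and the way they point to
one another, we show that
$$M(k)\geq k^{\,k-O(k^{8/9})}.$$
Hence $M(k)^{1/k}=(1+o(1))k$. A second, simpler construction gives
$M(k)\geq (1-o(1))(k/2+1)^{k-1}$ and exceeds the bound of Erd\H os and Lov\'asz already at $k=10$.
\end{abstract}

\section{Introduction}

We identify a hypergraph with its family $\cF$ of edges, which we also call {\it members}.
All families are finite, and $[n]$ stands for $\{1,\ldots,n\}$. A family is {\it $k$-uniform} if its
members are $k$-sets. It is {\it intersecting}, or a {\it clique}, if no two members are disjoint.
A set $Z$ {\it covers} $\cF$ if it meets every member, and the {\it covering number} $\tau(\cF)$ is
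the least size of a cover. We say that $\cF$ is {\it $2$-colorable} if the vertices can be colored
red and blue with no monochromatic member.

By the Erd\H os--Ko--Rado theorem~\cite{EKR}, for $n\geq 2k$ no $k$-uniform clique on $[n]$ is larger
than the family of all $k$-sets through one vertex. That family is $2$-colorable. In fact, for
$k\geq 2$ every $k$-uniform clique has a proper $3$-coloring: use red and blue on one member, and
green elsewhere. Erd\H os and Lov\'asz discovered that the cliques which need three colors have
bounded size, however many vertices are available. Let $M(k)$ denote the largest size of a
$k$-uniform clique that is not $2$-colorable. In particular, $M(1)=1$.

\begin{theorem}{\bf (Erd\H os--Lov\'asz~\cite{EL})}\label{EL}
For every positive integer $k$,
$$\lfloor (e-1)k!\rfloor\leq M(k)\leq k^k.$$
\end{theorem}

The paper~\cite{EL} raised a number of extremal problems on $3$-chromatic cliques;
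see~\cite{RC} for a survey and~\cite{BGS} for more recent work. Examples are scarce. A clique fails
to be $2$-colorable exactly when each of its covers contains a member. So a construction must
control {\it all} minimal covers, and each of them must have exactly $k$ elements.
As far as we know, the lower bound in Theorem~\ref{EL} has not been improved by any exponential
factor. We show here that the upper bound has the correct exponential order.

\section{The problem for cliques and main results}

Much of the later work concerns a wider class of families. Let $m(k)$ be the largest size of a
$k$-uniform clique with covering number $k$. By the remark above, $M(k)\leq m(k)$, and the upper
bound of Theorem~\ref{EL} holds for $m(k)$ as well. It was lowered by Tuza~\cite{tuza},
Cherkashin~\cite{cherkashin} (for $M(k)$), Arman and Retter~\cite{AR}, Frankl~\cite{frankl} and
Zakharov. See also the recent paper of Frankl, Wang, Yang and Zhang~\cite{FWYZ} on $m(k)$.

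\begin{theorem}{\bf (Zakharov~\cite{zakharov})}\label{zakharov}
As $k\to\infty$, we have $m(k)\leq k^k\exp(-k^{1/2+o(1)})$.
\end{theorem}

In the other direction, Lov\'asz~\cite{lovasz} conjectured that $m(k)=\lfloor (e-1)k!\rfloor$.
This was refuted in 1996; see also Majumder~\cite{majumder}.

\begin{theorem}{\bf (Frankl--Ota--Tokushige~\cite{FOT})}\label{FOT}
We have $m(k)\geq (k/2)^{k-1}$.
\end{theorem}

The same authors conjectured that $m(k)\leq(\mu k)^k$ for some constant $\mu<1$ and all large $k$.
Theorem~\ref{FOT} gives no lower bound for $M(k)$. A large covering number only excludes small
covers, while the chromatic condition also excludes large minimal covers. Indeed, for even $k\geq 6$
the family behind Theorem~\ref{FOT} is $2$-colorable, and so is every $k$-uniform clique that
contains it (Proposition~\ref{four-cycle}). Our main result determines $M(k)$ up to a subexponential
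factor.

\begin{theorem}{\bf (Main result)}\label{main}
There is a constant $C$ such that for all $k\geq 2$,
$$M(k)\geq k^{\,k-Ck^{8/9}}.$$
Consequently, $\lim_{k\to\infty}M(k)^{1/k}/k=1$.
\end{theorem}

The construction for Theorem~\ref{main} is effective only for very large $k$. For moderate $k$
we have the following bound, whose proof also introduces one of the main devices.

\begin{theorem}\label{triangles}
Let $k\geq 2$ and $h=\lceil\log_3(k-1)\rceil$. Then
$$M(k)\geq e^{-h^2/k}\,(k/2+1)^{k-1}.$$
If $k-1$ is a power of $3$, then the factor $e^{-h^2/k}$ can be omitted.
\end{theorem}

For example, $M(10)\geq 6^9=10077696$, while $\lfloor(e-1)10!\rfloor=6235301$.

Our point of view resembles the delta-system method~\cite{DEF}, in the form used by F\"uredi, Jiang
and Seiver~\cite{FJS} for linear paths. They record the kernels of a family in an auxiliary directed
graph, and they turn subgraphs of it back into hypergraphs by choosing petals that avoid a given
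set. We work in the opposite direction. We first fix the kernels and the arcs between them, and then
choose the petals so that we know exactly which sets can be avoided. The structure theorems of the
method are not needed. The closest earlier constructions are those of~\cite{EL} and~\cite{FOT}, where
the kernels form a tournament. Our rule for selecting arcs is modeled on Wegener's monotone address
function~\cite{wegener}.

Section 3 reduces the problem to the construction of what we call pure families with large kernels.
Section 4 treats kernel tournaments and proves Theorem~\ref{triangles}. Section 5 contains the proof
of Theorem~\ref{main}; it depends only on Section 3. Section 6 lists some remarks and open problems.

\section{Kernels and pure families}

Write $\cT(\cG)$ for the family of inclusion-minimal covers of $\cG$. If $\cG$ has no members,
then $\cT(\cG)=\{\emptyset\}$. The {\it join} of families $\cA_1,\ldots,\cA_s$ is
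$$\cA_1\vee\cdots\vee\cA_s=\{A_1\cup\cdots\cup A_s: A_i\in\cA_i \mbox{ for all } i\}.$$
The join of no families is $\{\emptyset\}$. For disjoint nonempty sets $S_1,\ldots,S_s$, let
$\Tr(S_1,\ldots,S_s)$ be the family of their {\it transversals}, that is, the $s$-sets with one element
in each $S_i$. We will use the following standard facts throughout.

\begin{lemma}\label{facts}
Let $Z$ be a set.
\begin{enumerate}
\item $Z$ covers $\cA_1\vee\cdots\vee\cA_s$ if and only if it covers some $\cA_i$.
\item $Z$ covers $\Tr(S_1,\ldots,S_s)$ if and only if it contains some $S_i$.
\item If $|X|=2b-1$, then $Z$ covers $\binom{X}{b}$ if and only if $|Z\cap X|\geq b$.
\item $Z$ covers $\cT(\cG)$ if and only if it contains a member of $\cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
A union avoids $Z$ exactly when each of its terms does. This gives (1), and (2) is a special case.
For (3), note that $X\setminus Z$ has a $b$-subset exactly when $|Z\cap X|\leq b-1$.
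For (4), a member of $\cG$ meets every cover of $\cG$. If $Z$ contains no member, then the vertices
outside $Z$ form a cover, and hence some minimal cover avoids $Z$.
\end{proof}

\begin{definition}
{\rm A family $\cH$ is {\it $t$-pure} if all of its minimal covers have size $t$. Equivalently, every
cover contains a cover with exactly $t$ elements. Pairwise disjoint nonempty sets $K_1,\ldots,K_t$ form a
{\it system of kernels} for $\cH$ if every member of $\cH$ contains one of them.}
\end{definition}

The next lemma extends the step by which the examples in~\cite{EL} and~\cite{FOT} are completed.

\begin{lemma}{\bf (The completion lemma)}\label{completion}
Let $1\leq t<k$. Let $\cH$ be a $t$-pure $k$-uniform clique with a system of kernels
$K_1,\ldots,K_t$. Then
$$M(k)\geq M(k-t)\prod_{i=1}^t|K_i|.$$
\end{lemma}
\begin{proof}
On a set of new vertices, take a $(k-t)$-uniform clique $\cB$ of size $M(k-t)$ that is not
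$2$-colorable. Put
$$\cF=\cH\cup\big(\cT(\cH)\vee\cB\big).$$
Since $\cH$ is $t$-pure, $\cF$ is $k$-uniform. It is a clique because $\cH$ and $\cB$ are cliques and
each member of $\cT(\cH)$ meets each member of $\cH$.

Consider a $2$-coloring in which no member of $\cH$ is monochromatic. Both color classes cover $\cH$,
so both contain a member of $\cT(\cH)$. Some $B\in\cB$ is monochromatic, and we can choose
$T\in\cT(\cH)$ of the same color. Then $T\cup B$ is a monochromatic member of $\cF$. Thus $\cF$ is not
$2$-colorable.

Finally, every transversal of $K_1,\ldots,K_t$ is a cover of size $t$, and is therefore minimal.
Hence $|\cF|\geq|\cB|\prod_i|K_i|$.
\end{proof}

Taking a single $k$-set for $\cH$ gives $M(k)\geq kM(k-1)$, and so $M(k)\geq k!$.
To approach $k^k$, we need a pure clique with nearly $k$ kernels, each of size nearly $k$.

\section{Kernel tournaments and a first bound}

The simplest way to make members with different kernels meet is to let one of them contain a vertex
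of the other's kernel. Let $D$ be a tournament on $[k-1]$, and take disjoint sets $K_i$ of size
$k-d^+(i)\geq 2$. The {\it blowup} of $D$ is the $k$-uniform clique
$$\cH_D=\bigcup_i\ \{K_i\}\vee\Tr(K_j: i\to j).$$
For the transitive tournament $\prod|K_i|=k!$, and this leads to the example of Erd\H os and Lov\'asz.
For even $k$, the {\it circular} tournament has arcs $i\to i+1,\ldots,i+k/2-1$ modulo $k-1$, and all
of its kernels have size $k/2+1$. This leads to the example of Frankl, Ota and Tokushige, in the form
described in~\cite{FK}. A short cycle in $D$ destroys the chromatic property.

\begin{proposition}\label{four-cycle}
Suppose that $D$ has a directed $4$-cycle whose four kernels each have more than $k/2$ elements.
Then every $k$-uniform clique containing $\cH_D$ is $2$-colorable.
\end{proposition}
\begin{proof}
Let the cycle be $1\to2\to3\to4\to1$. Color $K_1,K_3$ red and $K_2,K_4$ blue. Use both colors on
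every other kernel, and color any further vertices arbitrarily. Let $Z$ be a red cover of $\cH_D$.
It misses $K_2$, so by Lemma~\ref{facts} it contains some $K_j$ with $2\to j$. The only such kernel
that is entirely red is $K_3$. In the same way $Z\supseteq K_1$, and so $|Z|>k$. Blue covers are
treated symmetrically. Every member of a clique containing $\cH_D$ is a cover of $\cH_D$, so none is
monochromatic.
\end{proof}

For even $k\geq 6$, the steps $1,1,k/2-2,k/2-1$ give such a cycle in the circular tournament.

We overcome this obstacle in two steps. We build the tournament from nested triangles, and we let
each arc use only an initial segment of its target. The length of the segment is chosen so that a
cover containing all of it spends exactly one vertex for each kernel that it thereby disposes of.

For each index $j$ fix a long sequence of vertices, with different sequences disjoint, and let
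$K_j(a)$ be the set of its first $a$ terms. For a finite set $I$ of indices and an integer
$a\geq|I|$, we define a family $\cG_I(a)$ recursively. The family $\cG_\emptyset(a)$ has no members, and
$\cG_{\{j\}}(a)=\{K_j(a)\}$. If $|I|\geq2$, fix a partition $I=I_1\cup I_2\cup I_3$, independent of $a$,
whose sizes $t_1,t_2,t_3$ differ by at most one. With subscripts modulo $3$, put
\begin{equation}\label{recursion}
\cG_I(a)=\bigcup_{i=1}^3\ \cG_{I_i}(a-t_{i+1})\vee\cT\big(\cG_{I_{i+1}}(t_i+t_{i+1})\big).
\end{equation}

\begin{lemma}\label{nested}
Let $|I|=t\leq a\leq a'$.
\begin{enumerate}
\item $\cG_I(a)$ is $a$-uniform.
\item Every member of $\cG_I(a')$ contains a member of $\cG_I(a)$.
\item Every member of $\cG_I(a')$ meets every member of $\cG_I(a)$.
\item $\cG_I(a)$ is $t$-pure.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $t$. The cases $t\leq1$ are clear. For $t\geq 2$, item (1) follows from
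(\ref{recursion}) and the induction hypothesis for (1) and (4). Item (2) follows because the second
factor in (\ref{recursion}) does not depend on $a$.

By (2), it suffices to prove (3) when $a'=a$. Two members from the same term of (\ref{recursion})
meet by induction. A member from term $i+1$ contains a member of $\cG_{I_{i+1}}(a-t_{i+2})$. Since
$a-t_{i+2}\geq t_i+t_{i+1}$, it contains a member of $\cG_{I_{i+1}}(t_i+t_{i+1})$. Hence it meets every
member from term $i$. This proves (3).

For (4), let $Z$ be a set. Call part $i$ {\it covered} if $Z$ covers $\cG_{I_i}(a-t_{i+1})$, and
{\it occupied} if $Z$ contains a member of $\cG_{I_i}(t_{i-1}+t_i)$. By (3), an occupied part is covered.
By Lemma~\ref{facts}(1) and (4), $Z$ covers $\cG_I(a)$ if and only if
\begin{equation}\label{star}
\mbox{for each $i$, part $i$ is covered or part $i+1$ is occupied.}
\end{equation}
Suppose that (\ref{star}) holds. If no part is occupied, then all three are covered, and $Z$ contains
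a minimal cover for each. Their union has size $t_1+t_2+t_3=t$ and satisfies (\ref{star}).

Now suppose that some part $q$ is occupied. Then there is an occupied part $p$ such that part $p+1$
is covered. Indeed, if $p=q$ does not work, then part $q+2$ is occupied by (\ref{star}), and we can take
$p=q+2$. So $Z$ contains a member of $\cG_{I_p}(t_{p-1}+t_p)$ and a minimal cover for part $p+1$. Their
union has size $t_{p-1}+t_p+t_{p+1}=t$, and again satisfies (\ref{star}).
\end{proof}

\noindent{\it Proof of Theorem~\ref{triangles}.}
Define a tournament on $I$ by directing all arcs from $I_i$ to $I_{i+1}$ and continuing recursively
inside the parts. Let $d_j$ be the out-degree of $j$. By (\ref{recursion}) and induction, the sets
$K_j(a-d_j)$, $j\in I$, form a system of kernels for $\cG_I(a)$. Take $t=|I|=k-1$ and $a=k$.
Lemmas~\ref{completion} and~\ref{nested} give
$$M(k)\geq\prod_{j\in I}(k-d_j).$$
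Write $d_j=(t-1)/2+\delta_j$, so that $\sum\delta_j=0$. For $j\in I_i$, the number $\delta_j$ differs from
the corresponding number for $I_i$ by $(t_{i+1}-t_{i+2})/2$. Hence $|\delta_j|\leq h/2$, and all $\delta_j$
vanish if $t$ is a power of $3$. Put $\mu=k/2+1$. Using $1-x\geq e^{-x-x^2}$ for $|x|\leq1/2$, we obtain
$$\prod_{j\in I}(k-d_j)=\mu^t\prod_{j\in I}\Big(1-\frac{\delta_j}{\mu}\Big)
\geq\mu^t\exp\Big(-\frac{th^2}{4\mu^2}\Big)\geq\mu^te^{-h^2/k}.$$
This completes the proof. \qed

\section{Proof of Theorem~\ref{main}}

In a tournament on $k-1$ kernels the average out-degree is about $k/2$, so the approach of Section 4
cannot go past $(k/2+1)^{k-1}$. We now divide the kernels into groups, and we let the out-neighbors
of a member depend on the member. Two members from different groups will normally meet in a small
{\it grid}. A member may withdraw from some of its grids. It then has to {\it point} to a few other
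groups, and it takes some {\it filler} vertices to restore its size. The sizes are chosen so that
every way of covering a group has the same cost.

Let $r\geq2$ be an integer, and put
$$c=r^2,\qquad N=\binom c2+1,\qquad b=(r+1)N,\qquad n=2N(N-1),\qquad t=Nb+n.$$
There will be $N$ groups of $b$ kernels each, and $n$ further kernels. We prove the following.

\begin{theorem}\label{construction}
If $k\geq(r+7)N^2$, then there is a $t$-pure $k$-uniform clique with a system of $t$ kernels, each of
size at least $k-7N^2$.
\end{theorem}

Put $\lambda=2(c-1)(N+1)$ and $\kappa=k-n-b-c\lambda$. We have
$c\lambda=4(N^2-1)$, $b\leq N^2$ and $t=(r+3)N^2-2N$. Therefore
\begin{equation}\label{sizes}
k\geq t+4N^2,\qquad \kappa\geq(N-1)b,\qquad \kappa\geq k-7N^2,\qquad \lambda>(c-1)N=(r-1)b.
\end{equation}

We first list the vertices. The sets below are pairwise disjoint, apart from the stated inclusions.
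By (\ref{sizes}), all of the required subsets fit, and all of the numbers involved are positive.
\begin{itemize}
\item For each $a\in[N]$ there is a set $X_a$ of size $2b-1$, and there are kernels
$K_{a,1},\ldots,K_{a,b}$ of size $\kappa$. Each $K_{a,j}$ contains pairwise disjoint sets
$R^g_{a,j}$, $g\in[N]\setminus\{a\}$, of size $b-2N$.
\item For each $g\in[N]$ and $x\in[r]$ there is a collection $\cQ_{g,x}$ of $\lambda-(x-1)b$ sets, each of
size $b-xN$.
\item For each $s\in[n]$ there is a kernel $D_s$ of size $k-n+s$. It contains two disjoint sets: a set
$D'_s$ of size $Nb+s$, and a {\it grid} $\Gamma_s$, which is a disjoint union of $N+1$ {\it rows} of size
$N+1$.
\end{itemize}

Next we define an auxiliary graph. For each $g\in[N]$, fix a bijection $a\mapsto e_g(a)$ from
$[N]\setminus\{g\}$ to $\binom{[c]}2$. The pairs $(g,p)$ with $p\in[c]$ are the {\it ports} of group $g$.
Let $J$ be the graph on all ports in which, for $g\neq a$, the port $(g,p)$ is adjacent to $(a,q)$ if and
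only if $p\in e_g(a)$ and $q\in e_a(g)$. There are four edges between any two groups, so $J$ has
$4\binom N2=n$ edges. Every port has degree $2(c-1)$. Number the edges by $[n]$, and assign the grid
$\Gamma_s$ to edge $s$.

Suppose that edge $s$ joins $(g,p)$ to $(a,q)$, where $g<a$. The {\it patterns} of $(g,p)$ in $\Gamma_s$
are the rows, and the patterns of $(a,q)$ in $\Gamma_s$ are the transversals of the rows. All patterns
have $N+1$ elements, and patterns of opposite ends share exactly one vertex. By Lemma~\ref{facts}(2) and
the definition of a transversal, a set meets all patterns of one end if and only if it contains a
pattern of the other end.

Let $\cP_{g,p}$ be the family of sets formed by taking one pattern of $(g,p)$ in each of the $2(c-1)$
grids at this port. These sets have size $\lambda$. We say that $Z$ {\it blocks} the port $(g,p)$ if it
covers $\cP_{g,p}$. By Lemma~\ref{facts}(1), this happens if and only if, for some edge $s$ at $(g,p)$, the
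set $Z$ contains a pattern in $\Gamma_s$ of the other end of $s$. We call such a pattern a {\it blocker}
of $(g,p)$.

For $g\neq a$, the {\it pointers} from $g$ to $a$ are the members of the $b$-uniform family
$$\cA_{g,a}=\binom{X_a}{b}\cup\Tr(R^g_{a,1},\ldots,R^g_{a,b}).$$
By Lemma~\ref{facts}, $Z$ covers $\cA_{g,a}$ if and only if $|Z\cap X_a|\geq b$ and $Z\supseteq R^g_{a,j}$ for
some $j$. The {\it fillers} are the transversals of the collections $\cQ_{g,x}$.

For $g\in[N]$, $j\in[b]$ and $Y\subseteq[c]$ with $|Y|\leq r$, define
\begin{equation}\label{members}
\cG_g(j,Y)=\{K_{g,j}\}\ \vee\ \binom{X_g}{b}\ \vee\ \bigvee_{p\in[c]\setminus Y}\cP_{g,p}
\ \vee\ \bigvee_{a:\,e_g(a)\subseteq Y}\cA_{g,a}\ \vee\ \bigvee_{x=1}^{|Y|}\Tr(\cQ_{g,x}).
\end{equation}
Thus $Y$ is the set of ports from which the member withdraws. Let $\cG_g$ be the union of these families
over all $j$ and $Y$, and let $\cG=\bigcup_g\cG_g$.

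\medskip

{\bf Claim 1.} $\cG$ is a $(k-n)$-uniform clique.

\medskip

{\it Proof of Claim 1.}
Every edge of $J$ has at most one end in group $g$, so the factors in (\ref{members}) use pairwise
disjoint sets of vertices. Let $y=|Y|$. Exactly $\binom y2$ groups $a$ satisfy $e_g(a)\subseteq Y$.
Hence every member has size
$$\kappa+b+(c-y)\lambda+\binom y2b+\sum_{x=1}^y\big(\lambda-(x-1)b\big)=\kappa+b+c\lambda=k-n.$$

Two members of $\cG_g$ meet in $X_g$. Now let $G\in\cG_g(j,Y)$ and $G'\in\cG_a(j',Y')$, where $g\neq a$.
If $e_g(a)\subseteq Y$, then $G$ contains a pointer to $a$, and this pointer meets $G'$ in $X_a$ or in
$K_{a,j'}$. The case $e_a(g)\subseteq Y'$ is symmetric. Otherwise there are $p\in e_g(a)\setminus Y$ and
$q\in e_a(g)\setminus Y'$. The ports $(g,p)$ and $(a,q)$ are adjacent. The members $G$ and $G'$ contain
patterns of opposite ends in the grid of this edge, and so they meet. \qed

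\medskip

{\bf Claim 2.} A set $Z$ covers $\cG_g$ if and only if at least one of the following holds.
\begin{enumerate}
\item[(a)] $|Z\cap X_g|\geq b$.
\item[(b)] $Z$ meets each of $K_{g,1},\ldots,K_{g,b}$.
\item[(c)] $Z$ blocks at least $r+1$ ports of $g$.
\item[(d)] For some $x\in[r]$, $Z$ blocks at least $x$ ports of $g$ and contains a set from $\cQ_{g,x}$.
\item[(e)] For some $a\neq g$, $Z$ blocks both ports $(g,p)$ with $p\in e_g(a)$, satisfies
$|Z\cap X_a|\geq b$, and contains $R^g_{a,j}$ for some $j$.
\end{enumerate}

{\it Proof of Claim 2.}
Let $Y_0$ be the set of $p\in[c]$ such that $Z$ blocks $(g,p)$. Suppose that some
$G\in\cG_g(j,Y)$ avoids $Z$. Then (a) and (b) fail, and $Y_0\subseteq Y$. As $|Y|\leq r$, (c) fails too.
For every $x$ with $1\leq x\leq|Y_0|$, the member $G$ contains a transversal of $\cQ_{g,x}$, so (d) fails.
For every $a$ with $e_g(a)\subseteq Y_0$, it contains a pointer from $g$ to $a$, so (e) fails.

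Conversely, suppose that all five conditions fail. Then $|Y_0|\leq r$, and some $K_{g,j}$ avoids $Z$.
The set $Z$ covers none of the factors of $\cG_g(j,Y_0)$ in (\ref{members}). By Lemma~\ref{facts}(1), it
does not cover $\cG_g$. \qed

\medskip

The next claim is the heart of the proof. Call a set {\it good} if it covers $\cG$ and meets each of
$D_1,\ldots,D_n$.

\medskip

{\bf Claim 3.} Every good set contains a good set of size exactly $t$.

\medskip

{\it Proof of Claim 3.}
Let $Z$ be good. For each $g$, select a condition of Claim 2 that holds, and select (a) whenever it holds.
According to the selected condition, choose inside $Z$ a set $S_g$ and blockers of $\pi_g$ different
ports of $g$, as follows.
\begin{center}
\begin{tabular}{c|l|c|c}
condition & $S_g$ & $|S_g|$ & $\pi_g$\\ \hline
(a) & a $b$-subset of $X_g$ & $b$ & $0$\\
(b) & a transversal of $K_{g,1},\ldots,K_{g,b}$ & $b$ & $0$\\
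(c) & $\emptyset$ & $0$ & $r+1$\\
(d) & a set from $\cQ_{g,x}$ & $b-xN$ & $x$\\
(e) & the set $R^g_{a,j}$ & $b-2N$ & $2$
\end{tabular}
\end{center}
In case (e) the two ports are those given by $e_g(a)$. In all five cases,
\begin{equation}\label{cost}
|S_g|+\pi_gN=b.
\end{equation}
Note that if $g$ uses (e) with the group $a$, then $|Z\cap X_a|\geq b$, and so $a$ uses (a).

The sets $S_g$ avoid all the $D_s$, and they are pairwise disjoint. Indeed, the sets $R^g_{a,j}$ for
different $g$ are disjoint. The only other possible overlap is between a set $R^g_{a,j}$ and a transversal
of the kernels of group $a$. The latter is not chosen, since $a$ uses (a).

Let $\nu_s$ be the number of blockers chosen in $\Gamma_s$. At most one blocker is chosen for each end of
edge $s$, so $\nu_s\leq2$. If $\nu_s\geq1$, let $E_s$ be the union of these blockers. If $\nu_s=0$, let $E_s$
consist of one vertex of $Z\cap D_s$. When $\nu_s=2$, one blocker is a row and the other is a transversal, so
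$|E_s|=2(N+1)-1$. Thus in all three cases
$$E_s\subseteq Z\cap D_s\qquad\mbox{and}\qquad|E_s|=\nu_sN+1.$$
Put $Z'=\bigcup_gS_g\cup\bigcup_sE_s$. Since $\sum_s\nu_s=\sum_g\pi_g$, equation (\ref{cost}) yields
$$|Z'|=\sum_g|S_g|+N\sum_g\pi_g+n=Nb+n=t.$$
The set $Z'$ meets every $D_s$. For every $g$ it still satisfies the selected condition; in case (e), the
required $b$ vertices of $X_a$ are supplied by $S_a$. By Claim 2, $Z'$ is good. \qed

\medskip

It remains to force a cover to meet the sets $D_s$. We place these kernels in a transitive tournament and,
as in Section 4, direct the arcs into the shortened sets $D'_s$. Let
$$\cH=\Big(\cG\vee\Tr(D'_1,\ldots,D'_n)\Big)\ \cup\ \bigcup_{s=1}^n\Big(\{D_s\}\vee\Tr(D'_{s+1},\ldots,D'_n)\Big),$$
where the last term, for $s=n$, is just $\{D_n\}$.

\medskip

{\bf Claim 4.} $\cH$ is a $t$-pure $k$-uniform clique.

\medskip

{\it Proof of Claim 4.}
Members of $\cG$ meet $D_s$ only inside $\Gamma_s$, which is disjoint from $D'_s$. So $\cH$ is $k$-uniform,
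by Claim 1 and the choice of $|D_s|$. Two members of the first term meet by Claim 1. A member containing
$D_s$ meets every member of its own term and of every earlier term. Hence $\cH$ is a clique.

Let $Z$ be a cover of $\cH$. Suppose first that $Z$ contains none of the sets $D'_s$. By
Lemma~\ref{facts}(1) and (2), $Z$ is good. By Claim 3 it contains a good set of size $t$, and every good set
covers $\cH$.

Otherwise, let $s$ be the largest index with $D'_s\subseteq Z$. By Lemma~\ref{facts} again, $Z$ meets each
of $D_{s+1},\ldots,D_n$. The set $D'_s$, together with one vertex of $Z$ from each of these kernels, covers
$\cH$. Its size is $(Nb+s)+(n-s)=t$. \qed

\medskip

The $Nb$ sets $K_{g,j}$ and the $n$ sets $D_s$ form a system of kernels for $\cH$. By (\ref{sizes}) and
$n\leq 2N^2$, each has size at least $k-7N^2$. This proves Theorem~\ref{construction}.

\medskip

\noindent{\it Proof of Theorem~\ref{main}.}
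By enlarging $C$ we may assume that $k$ is large. As functions of $r$, we have $N^2=r^8/4+O(r^6)$, and both
$t$ and $(r+7)N^2$ equal $r^9/4+O(r^8)$. Let $r$ be the largest integer with $(r+7)N^2\leq k$. Then
$k=r^9/4+O(r^8)$, and so
$$N^2=O(k^{8/9})\qquad\mbox{and}\qquad 0<k-t=O(k^{8/9}).$$
By Theorem~\ref{construction} and Lemma~\ref{completion},
$$M(k)\geq(k-7N^2)^t\geq k^t\,e^{-14N^2}\geq k^{\,k-Ck^{8/9}}$$
for a suitable constant $C$. The statement about the limit follows from this and Theorem~\ref{EL}. \qed

\section{Remarks and Problems}

\subsection{The error term}
We have not determined the subexponential factor. Theorems~\ref{zakharov} and~\ref{main} give
$$k^{1/2+o(1)}\leq\log\frac{k^k}{M(k)}\leq O(k^{8/9}\log k).$$
We made no attempt to optimize the exponent $8/9$.

\begin{problem}
Determine the order of magnitude of $\log(k^k/M(k))$.
\end{problem}

The proof of Theorem~\ref{zakharov} uses only the covering number. It would be interesting to have an
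upper bound that also exploits the absence of large minimal covers.

\subsection{Covering number}
Since $M(k)\leq m(k)$, Theorem~\ref{main} shows that a bound of the form $(\mu k)^k$ with $\mu<1$, as
conjectured in~\cite{FOT}, fails even within the class of $3$-chromatic cliques.

\subsection{Self-dual functions}
A $k$-uniform clique that is not $2$-colorable is the family of minterms of a monotone self-dual Boolean
function, and conversely. So Theorem~\ref{main} gives such functions with $k^{k-O(k^{8/9})}$ minterms,
all of size exactly $k$. The equality of the sizes is the whole difficulty. Let $K_1,\ldots,K_{k-1}$ be
disjoint $(k-1)$-sets and let $u,v$ be new vertices. The sets $\{u,v\}$, the sets $K_i\cup\{u\}$, and the sets
$T\cup\{v\}$ with $T\in\Tr(K_1,\ldots,K_{k-1})$ form a clique that is not $2$-colorable. It has more than
$(k-1)^{k-1}$ members, and only one of them has size different from $k$.

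\subsection{Other kernel tournaments}
Lemma~\ref{nested} shows that a tournament built from nested triangles has a pure blowup once its arcs
are suitably shortened. We do not know which other tournaments have this property. In particular, we do
not know whether the circular tournaments do.

\end{document}
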